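# Collapsed Manifolds with Bounded Ricci Curvature Whose Limit Is Nowhere a Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gromov–Hausdorff limit of $n$-manifolds with bounded sectional curvature is a manifold on an open dense set. So is a non-collapsed limit of $n$-manifolds with bounded Ricci curvature. We prove that this fails completely for collapsed limits with bounded Ricci curvature. For every $n\ge 6$ and $\delta>0$, there are closed $n$-manifolds with $|\mathrm{Ric}|\le\delta$ and $\mathrm{diam}\le 1$ converging to a space in which no non-empty open set is a topological manifold. The local Riemannian universal covers of these manifolds collapse at every point. Limits without manifold points were known under a lower Ricci bound alone, by work of Hupp–Naber–Wang and of Zhou.

Our limits are obtained from a closed orientable manifold by drilling a dense family of thin tubes, each modeled on a Riemannian Schwarzschild metric. We show that the two-sided bound survives the drilling if the tube follows a closed geodesic of a certain conformal metric. We then lead such a geodesic into any given open set by scattering it off auxiliary tubes.

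## 0. Introduction

A sequence of closed $n$-manifolds $M_i$ of bounded diameter is said to collapse if $\mathrm{vol}(M_i)\to0$ under some fixed curvature bound. In this paper we show that a two-sided bound on Ricci curvature does not force the limit of such a sequence to be a manifold near any point (Theorem A).

We first recall the case of bounded sectional curvature.

**Theorem 0.1** ([Fu], [CFG]). *Let $M_i\xrightarrow{GH}X$, with $|\sec_{M_i}|\le 1$ and $X$ compact. Then $X$ is the quotient of a $C^{1,\alpha}$-Riemannian manifold by an isometric $O(n)$-action, and for $i$ large there is a singular fibration $M_i\to X$ with infra-nil fibers. In particular, an open dense subset of $X$ is a manifold.*

A basic problem is to decide how much of this picture remains for Ricci curvature. Anderson [An2] showed that the fibration can fail when $|\mathrm{Ric}_{M_i}|\le n-1$, but his limits are smooth.

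Rong [Ro] recovers the fibration from a hypothesis on local covers. Let $\widetilde{\mathrm{vol}}(B_\rho(x))$ be the volume of the $\rho$-ball about a lift of $x$ in the universal cover of $B_\rho(x)$. A manifold has *local $(\rho,v)$-bound Ricci covering geometry* if $\mathrm{Ric}\ge-(n-1)$ and $\widetilde{\mathrm{vol}}(B_\rho(x))\ge v$ for all $x$.

**Theorem 0.2** (Nilpotent fiber bundles, [Hu], [Ro]). *Suppose that closed $n$-manifolds $M_i$ with local $(\rho,v)$-bound Ricci covering geometry converge to a closed Riemannian manifold $N$. Then for $i$ large, $M_i$ fibers over $N$ with infra-nil fiber and affine structural group.*

Singular fibrations under a Reifenberg condition on the local covers were recently constructed by J. Wang [Wa]. Rong's hypothesis is motivated in part by known collapsing Calabi–Yau metrics, which satisfy it away from a set of lower dimension.

There is other evidence that a two-sided Ricci bound might, by itself, produce a large regular region. Without collapse, $X$ is a $C^{1,\alpha}$-manifold off a closed set of codimension four ([An1], [CC], [CN]). Collapsing Einstein $4$-manifolds of bounded Euler number have bounded curvature away from finitely many points [CT]. In higher dimensions, regularity holds at almost Euclidean points of the limit where the local fundamental group has maximal rank [NZ].

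A lower bound alone is not enough.

**Theorem 0.3** ([HNW], [Zh]). *There are collapsed limits of manifolds with $\mathrm{Ric}\ge-(n-1)$ in which no non-empty open set is a topological manifold.*

These constructions use regions of very large positive Ricci curvature. They leave the following question, which to our knowledge has remained open (compare [Na], [HNW]).

**Question 0.4.** Let $M_i\xrightarrow{GH}X$ with $|\mathrm{Ric}_{M_i}|\le n-1$. Is some open dense subset of $X$ a topological manifold?

Our main result gives a negative answer. Throughout, $|\mathrm{Ric}|$ is the operator norm.

**Theorem A** (Limits without manifold points). *Let $N$ be a closed connected orientable Riemannian $m$-manifold, $m\ge4$. Let $\Lambda>\max|\mathrm{Ric}_N|$ and $\epsilon>0$. There are closed $(m+2)$-manifolds $M_i$ with isometric $T^2$-actions and a compact space $X$ such that*
$$|\mathrm{Ric}_{M_i}|<\Lambda,\qquad M_i\xrightarrow{GH}X,$$
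*and the following hold.*

(A1) *$d_{GH}(X,N)<\epsilon$.*

(A2) *$X$ is homeomorphic to a closed nowhere dense subset of $N$ whose complement has volume less than $\epsilon$.*

(A3) *For every non-empty open $U\subset X$, the image of $H_{m-2}(U;\mathbb Z)\to H_{m-2}(X;\mathbb Z)$ has infinite rank.*

*In particular, no non-empty open subset of $X$ is a topological manifold, a manifold with boundary, or an orbifold.*

Taking for $N$ a small flat $4$-torus and multiplying by shrinking flat tori, we obtain almost Ricci flat examples.

**Corollary 0.5.** *For $n\ge6$ and $\delta>0$, there are closed $n$-manifolds with $|\mathrm{Ric}|\le\delta$ and $\mathrm{diam}\le1$ converging to a space that is nowhere a manifold.*

The hypothesis of Theorem 0.2 fails on every ball of these manifolds.

**Theorem B** (All local covers collapse). *The sequence in Theorem A can be chosen so that, for every $\rho>0$,*
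$$\sup_{x\in M_i}\widetilde{\mathrm{vol}}(B_\rho(x))\to0 .$$

*Remark 0.6.* The metrics on $M_i$ are not claimed to be Einstein. We do not settle Question 0.4 for Einstein metrics, or in dimensions four and five.

We conclude the introduction by describing the approach and its sources. Anderson [An2] inserts a Schwarzschild metric in which a short circle of the fiber bounds a disk. We instead fill in a circle of definite length that winds densely in a small $2$-torus, as in Dehn filling [An3]. This leaves a hole of definite size in the limit. A dense family of holes is also the mechanism of [Zh].

The difficulty is that a hole cannot be put at an arbitrary place. Near an existing hole the length of the circle varies rapidly, and its gradient obstructs the gluing of a new round hole. We therefore drill tubes, whose bending can balance the gradient. The balancing condition is known in physics as the blackfold equation ([EHNO], [CE]). For us it says that the core of the tube is a geodesic of a conformal metric, and we prove that it is the only obstruction. It remains to find a closed geodesic through a prescribed ball. We do this by turning geodesics with thinner tubes drilled for that purpose.

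The paper is organized as follows.

In Section 1, we fix the class of metrics and the analytic tools.

In Section 2, we reduce Theorem A to Theorems 2.1 and 2.2.

In Section 3, we prove Theorem 2.1, on drilling one hole.

In Section 4, we prove Theorem 2.2, on placing a tube.

In Section 5, we prove Theorem B.

## 1. Preliminaries

Fix $N$, $m$ and $\Lambda$ as in Theorem A.

### 1.1. Perforations

A *perforation* is a triple $P=(B,h,u)$ of the following kind. The manifold $B$ is obtained from $N$ by removing the interiors of finitely many disjoint *holes*. Each hole is a smoothly embedded disk $D^m$ or *tube* $S^1\times D^{m-1}$. The metric $h$ and the function $u$ are smooth on $B$, with $u>0$ in the interior and $u=0$ on $\partial B$. We put
$$g=h+u^2d\theta^2$$
and require:

(1.1.1) Each component $H$ of $\partial B$ has a rational *period* $\ell_H>0$. For $\theta\in\mathbb R/\ell_H\mathbb Z$, the metric $g$ over a collar of $H$ extends smoothly to $H\times D^2$ when the circles over $H$ are collapsed. Different components have different periods.

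(1.1.2) $\sup|\mathrm{Ric}_g|<\Lambda$.

(1.1.3) The *flat set*, that is, the largest open set on which $h$ is flat and $u=1$, is not empty.

A *meridian* of a tube is a sphere $\{\mathrm{pt}\}\times S^{m-2}$ in its boundary.

Since the periods differ, $g$ is not a metric on a closed manifold. A second circle repairs this.

**Lemma 1.1.4** (Realization). *For every perforation there are closed $(m+2)$-manifolds $M$ with $|\mathrm{Ric}_M|<\Lambda$ and an isometric $T^2$-action, such that $M/T^2=(B,h)$ and the orbits have arbitrarily small diameter.*

*Proof.* Choose a small $\ell>0$ with $\ell_H\in\ell\mathbb Z$ for all $H$. Choose a smooth function $f$ on $B$ equal to $1/\ell_H$ near each $H$. For $\eta>0$ let $T^2=\mathbb R^2/(\ell\mathbb Z\times\eta\mathbb Z)$, with coordinates $(\theta,z)$. The vector $v_H=(\ell_H,\eta)$ is primitive in the lattice. Form $M$ from $B\times T^2$ by collapsing the circle $v_H$ over each $H$, and give it the metric
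$$h+u^2d\theta^2+(dz-\eta f\,d\theta)^2. \tag{1.1.5}$$

Near $H$, the function $z'=z-\eta\theta/\ell_H$ is invariant under $v_H$. Thus (1.1.5) is there the quotient of the smooth product $g+dz'^2$ on $H\times D^2\times\mathbb R$ by an infinite cyclic group that translates $z'$. In particular it is smooth.

Off $\operatorname{supp}df$ the metric is locally the product of $g$ with a line. On $\operatorname{supp}df$ it converges smoothly to $g+dz^2$ as $\eta\to0$. Hence $|\mathrm{Ric}_M|<\Lambda$ for $\eta$ small. The orbits have diameter at most $C(P)(\ell+\eta)$. ∎

A perforation $P'=(B',h',u')$ is an *$\epsilon$-refinement* of $P$ if $B'$ is obtained by removing further holes from the interior of $B$, and:

- $h'\ge e^{-\epsilon}h$ and $|d_{h'}-d_h|\le\epsilon$ on $B'$;
- every point of $B\setminus B'$ has $h$-distance at most $\epsilon$ from $\partial B'$;
- $B\setminus B'$ has volume at most $\epsilon$ in the original metric of $N$.

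Here $d_h$ is the length distance on $B$. Note that $\partial B\subset\partial B'$, and that an $\epsilon'$-refinement of an $\epsilon$-refinement is an $(\epsilon+\epsilon')$-refinement.

### 1.2. The Schwarzschild metrics

Let $q\ge3$ and $\lambda=(q-2)/2$. For $x\in\mathbb R^q$ with $|x|\ge1$, put
$$s=\log|x|,\qquad U=\tanh\lambda s,\qquad W=(2\cosh\lambda s)^{1/\lambda}.$$
Let $g_S$ be the unit metric on $S^{q-1}$. The Riemannian Schwarzschild metric is
$$g_q=U^2d\tau^2+W^2(ds^2+g_S)=U^2d\tau^2+(1+|x|^{2-q})^{2/\lambda}|dx|^2 .$$
If $\tau$ has period $\ell_q=2^{1+1/\lambda}\pi/\lambda$, it is a complete Ricci flat metric on $\Sigma_q=\mathbb R^2\times S^{q-1}$. At infinity,
$$g_q=d\tau^2+|dx|^2+Q+O(|x|^{4-2q}),\qquad Q=4|x|^{2-q}\Big(\frac{|dx|^2}{q-2}-d\tau^2\Big). \tag{1.2.1}$$
On $\mathbb R\times\Sigma_q$ we write $G=d\sigma^2+g_q$. The flat metric to which $G$ is asymptotic is $e=d\sigma^2+|dx|^2+d\tau^2$.

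### 1.3. Linear theory

A tensor on $\mathbb R\times\Sigma_q$ is *invariant* if it is preserved by translations of $\sigma$ and $\tau$ and by $\tau\mapsto-\tau$. We write $a=O(|x|^\mu)$ if $|\nabla^ja|\le C_j|x|^{\mu-j}$ for all $j$.

Let $\Delta$ denote $\nabla^*\nabla$ on functions and $1$-forms, and the Lichnerowicz Laplacian on symmetric $2$-tensors, all with respect to $G$. Let $\beta=\delta+\frac12d\operatorname{tr}$ be the Bianchi operator, and $L$ the linearization of $\mathrm{Ric}$ at $G$. As $G$ is Ricci flat,
$$L=\tfrac12\Delta-\delta^*\beta,\qquad \beta\Delta=\Delta\beta,\qquad \beta(\mathcal L_ZG)=\Delta Z^\flat .$$

On the end, invariant tensors are vector-valued functions of $x$, and $\Delta$ is asymptotic to the Euclidean Laplacian with relative error $O(|x|^{2-q})$. The standard weighted theory ([LM], [Ba]) gives the following for invariant tensors.

(1.3.1) Let $\mu>2-q$ be a non-integer, and let $S=O(|x|^{\mu-2})$. Suppose $S$ is $L^2(\Sigma_q)$-orthogonal to every $b=O(|x|^{2-q-\mu})$ with $\Delta b=0$. Then $\Delta a=S$ has a solution $a=O(|x|^\mu)$, depending linearly and continuously on $S$.

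(1.3.2) Let $\Delta a=0$ and $a=O(|x|^\mu)$. Then the coefficients of $a$ are harmonic polynomials of degree at most $\mu$, up to an error $O(|x|^{\mu'})$ for any $\mu'>\max\{\mu-1,2-q\}$.

By the maximum principle, decaying harmonic functions and $1$-forms vanish. So there are harmonic functions $f_i=x_i+O(|x|^{1/2})$, $1\le i\le q$, which we take to be odd in $x$. By (1.3.2):

(1.3.3) An invariant harmonic $1$-form that is $O(|x|^{1/2})$ is a linear combination of $d\sigma$ and the $df_i$.

### 1.4. Logarithmic cut-offs

Let $\Gamma$ be an embedded closed curve in the interior of a perforation. Its normal bundle is trivial since $N$ is orientable. Parametrize $\Gamma$ by arc length $t$ for $u^{-2}h$, and let $u_0(t)$ be the value of $u$ on $\Gamma$. There are tubular coordinates $(t,y)$, $y\in\mathbb R^{m-1}$, such that
$$g=u_0(t)^2(dt^2+|dy|^2+d\theta^2)\quad\text{along }\Gamma=\{y=0\}. \tag{1.4.1}$$

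**Lemma 1.4.2.** (i) *There are perforations $(N,h,1)$ without holes, with $h$ arbitrarily $C^1$-close to the given metric.*

(ii) *Given $P$ and $\Gamma$ as above, there is a perforation arbitrarily $C^1$-close to $P$ such that $\mathrm{Ric}_g=0$ along $\Gamma$. It has the same $1$-jet as $P$ along $\Gamma$, and equals $P$ outside any given neighborhood of $\Gamma$.*

*Proof.* For small $a>0$, choose $\zeta(|y|)\in[0,1]$ equal to $1$ near $0$ and supported in $|y|\le a$, with $|y||\zeta'|+|y|^2|\zeta''|\le a$. Such a function is obtained by letting $\zeta$ vary slowly in $\log|y|$.

(i) In normal coordinates at a point, write the given metric as $|dy|^2+K$, where $K=O(|y|^2)$. The metric $|dy|^2+(1-\zeta)K$ is flat near $0$, and its Ricci tensor is $(1-\zeta)\mathrm{Ric}_N+O(a)$.

(ii) Let $q=m-1$, and let $\Pi$ be the projection onto the $y$-directions. For a constant symmetric tensor $T$, the flat linearized Ricci operator sends $|y|^2T$ to
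$$-qT+\Pi T+T\Pi-(\operatorname{tr}T)\Pi .$$
Considering the tangential, mixed and normal blocks in turn shows that this map of $T$ is injective for $q\ge3$, hence bijective. It commutes with $\theta\mapsto-\theta$. So there is $K=|y|^2T(t)$, invariant under this reflection, with $\mathrm{Ric}_{g+K}=0$ along $\Gamma$. The metric $g+\zeta K$ has Ricci tensor $(1-\zeta)\mathrm{Ric}_g+O(a)$, and it has the required properties for $a$ small. ∎

## 2. Outline of Proof of Theorem A

A *trajectory* of a perforation is a geodesic, in the interior of $B$, of the conformal metric
$$\hat h=u^{2(m-2)}h .$$
The first ingredient says where a hole can be drilled.

**Theorem 2.1** (Drilling). *Let $P$ be a perforation, and let $\Gamma$ be one of the following:*

- *a point of the flat set, with Euclidean coordinates $y$ centered there;*
- *an embedded closed trajectory along which $\mathrm{Ric}_g=0$, with the coordinates (1.4.1).*

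*Let $q$ be the codimension of $\Gamma$, and $V$ a neighborhood of $\Gamma$. For all small $r>0$ with $r\ell_q\in\mathbb Q$, there is a perforation $P_r$ with the one new hole $\{|y|\le r\}$, whose metric $g_r$ satisfies:*

(2.1.1) *$g_r=g$ outside $V$, and $|\partial^j(g_r-g)|\le C_jr^{1/2}|y|^{-j-1/2}$ for $|y|\ge3r$.*

(2.1.2) *After dilation by $1/r$ about a point of $\Gamma$, $g_r$ converges smoothly on compact sets to a constant multiple of $g_m$ (if $\Gamma$ is a point) or of $G$ (if $\Gamma$ is a curve).*

(2.1.3) *$P_r$ is an $\epsilon_r$-refinement of $P$, where $\epsilon_r\to0$.*

The second ingredient says that suitable trajectories can be found everywhere.

**Theorem 2.2** (Placing a tube). *Let $P$ be a perforation, let $O\subset N$ be an open set meeting $B$, and let $\epsilon>0$. Some $\epsilon$-refinement of $P$ has a new tube with a meridian contained in $O$.*

*Proof of Theorem A, assuming Theorem 2.2.* Let $O_0,O_1,\dots$ run through a countable base of the topology of $N$, each member occurring infinitely often. Choose $\epsilon_i>0$ with small sum, and put $\delta_i=\sum_{j\ge i}\epsilon_j$.

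Start with $P_0$ from Lemma 1.4.2(i). If $O_i$ meets $B_i$, let $P_{i+1}$ be an $\epsilon_i$-refinement of $P_i$ given by Theorem 2.2 for $O_i$. Otherwise let $P_{i+1}=P_i$. Put
$$X=\bigcap_iB_i\subset N .$$
This compact set contains every $\partial B_i$.

The distances $d_{h_i}$ converge uniformly on $X$ to a continuous function $d\ge e^{-\delta_0}d_{h_0}$. Hence $d$ is a metric inducing the subspace topology. The inclusion $(X,d)\to(B_i,d_{h_i})$ has distortion at most $\delta_i$ and $\delta_i$-dense image. Let $M_i$ realize $P_i$ as in Lemma 1.1.4, with $\eta_i\to0$ and with the diameters of the orbits tending to zero. Then $M_i\xrightarrow{GH}X$. If $\delta_0$ is small and $h_0$ is close to the given metric, then (A1) and the volume bound in (A2) hold.

Let $O\subset N$ be an open set meeting $X$. By construction, $O\cap X$ contains meridians of infinitely many tubes. In particular $O\not\subset X$, so $X$ is nowhere dense.

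Take $l$ of these tubes, and let $Z$ be the union of their cores. In the exact sequence
$$H_{m-1}(N)\to H_{m-1}(N,N\setminus Z)\cong\mathbb Z^l\to H_{m-2}(N\setminus Z),$$
the standard generators of $\mathbb Z^l$ map to the meridians. So the meridians span a subgroup of rank at least $l-b_{m-1}(N)$ in $H_{m-2}(N\setminus Z)$. The same then holds in $H_{m-2}(X)$, since $X\subset N\setminus Z$. Letting $l\to\infty$ gives (A3).

Finally, (A3) excludes contractible open subsets, which gives the last assertion. ∎

## 3. Proof of Theorem 2.1

We correct a family of Schwarzschild metrics along $\Gamma$ to second order in $r$. The obstructions lie in the decaying kernel of $\Delta$, which we determine first.

### 3.1. The kernel

The following is a form of the linearized uniqueness of static black holes (compare [Ko]). We give a proof using the conformal cylinder of [AM].

**Lemma 3.1.1.** *Let $b$ be an invariant symmetric $2$-tensor with $\Delta b=0$ and $b=O(|x|^\mu)$ for some $\mu<0$. Then $b$ is a linear combination of the $\nabla^2f_i$.*

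*Proof.* The components of $b$ involving $d\sigma$ are a decaying harmonic function and a decaying harmonic $1$-form, so they vanish. So does $\beta b$. Thus $b$ is a tensor on $\Sigma_q$ with $Lb=0$. By (1.3.2), $b=O(|x|^{2-q+1/4})$.

Any metric $h+u^2d\tau^2$ with $0<u<1$ over a $q$-dimensional base can be written as $U(s)^2d\tau^2+W(s)^2\tilde h$. This defines a function $s$ and a metric $\tilde h$. Ricci flatness is equivalent to
$$\operatorname{tr}\nabla^2s=0,\qquad \mathrm{Ric}_{\tilde h}=2\lambda\big(\coth(2\lambda s)\nabla^2s+|\nabla s|^2\tilde h-ds\otimes ds\big), \tag{3.1.2}$$
where all operations refer to $\tilde h$. For $g_q$ we have $\tilde h=ds^2+g_S$ on $[0,\infty)\times S^{q-1}$.

The tensor $b$ gives a solution $(\dot s,\dot{\tilde h})$ of the linearization of (3.1.2). Since $1-U^2\sim4|x|^{2-q}$, this solution and its derivatives are $O(e^{s/4})$ on the cylinder. Since $b$ is smooth on $\Sigma_q$, it extends smoothly across $s=0$, with $\dot s$ odd and $\dot{\tilde h}$ invariant under $s\mapsto-s$.

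*Step 1: the variation $\varphi$ of $|\nabla s|^2$ vanishes.* Bochner's formula and (3.1.2) give
$$\operatorname{tr}\nabla^2|\nabla s|^2=2|\nabla^2s|^2+2\lambda\coth(2\lambda s)\langle\nabla s,\nabla|\nabla s|^2\rangle .$$
On the cylinder $\nabla^2s=0$. So the coefficient $\varphi_\nu(s)$ of $\varphi$ along a spherical harmonic of eigenvalue $\nu\ge0$ satisfies
$$\Big(\frac{\varphi_\nu'}{\sinh2\lambda s}\Big)'=\frac{\nu\,\varphi_\nu}{\sinh2\lambda s}.$$
Every smooth invariant metric on $\Sigma_q$ has $|\nabla u|_h=2\pi/\ell_q$ where $u=0$. Hence $\varphi_\nu(0)=0$.

If $\varphi_\nu\not\equiv0$, then $\varphi_\nu\varphi_\nu'>0$ at some point. From there on $|\varphi_\nu'|/\sinh2\lambda s$ is non-decreasing, so $|\varphi_\nu|$ grows at least like $e^{2\lambda s}$. This is impossible, as $2\lambda\ge1$.

*Step 2: $b$ is a Lie derivative.* Let $Z=\dot s\,\partial_s+Y$, where $Y$ is tangent to the spheres and is determined by
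$$Y(0)=0,\qquad (\partial_sY)^\flat=\dot{\tilde h}(\partial_s,\cdot)|_{TS^{q-1}}-d_S\dot s .$$
By parity, $Z$ is a smooth invariant vector field on $\Sigma_q$, and $Z=O(|x|^{5/4})$. Subtract the Lie derivative along $Z$ from the variation. By Step 1, what remains has $\dot s=0$, and $\dot{\tilde h}$ is a family $c(s)$ of symmetric tensors on $S^{q-1}$. The linearization of (3.1.2) gives
$$\operatorname{tr}c'=0,\qquad \operatorname{div}c'=0,\qquad \mathrm{Ric}_S'(c)-2\lambda c=\tfrac12c''+\lambda\coth(2\lambda s)c',$$
where $\mathrm{Ric}_S'$ is the linearized Ricci operator of $g_S$.

Write $c=c_1+c_2$, with $c_1$ trace free and divergence free, and $c_2=\mathcal L_{Y_0}g_S+fg_S$. The first two equations say that $c_2$ is independent of $s$. The third equation respects the decomposition, and its first part is
$$c_1''+2\lambda\coth(2\lambda s)c_1'=(\nabla^*\nabla+2)c_1 .$$
Hence $\sinh(2\lambda s)\langle c_1,c_1'\rangle_{L^2}$ is non-decreasing and vanishes at $s=0$. So $\|c_1\|_{L^2}$ is non-decreasing. On the other hand, $c_1$ is the trace free, divergence free part of $W^{-2}b$ restricted to the sphere, and this tends to zero. Thus $c_1=0$.

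The second part is $\mathrm{Ric}'_S(fg_S)=(q-2)fg_S$. Its trace says that $f$ is a first spherical harmonic. Then $fg_S=-\nabla^2f$, so $c_2$ is a Lie derivative on the sphere. Adding the corresponding vector field to $Z$, we get
$$b=\mathcal L_Zg_q,\qquad Z=O(|x|^{5/4}).$$

*Step 3.* Since $\beta b=0$, the field $Z$ is harmonic. By (1.3.2), $Z=Ex+O(|x|^{1/2})$ for a constant matrix $E$. As $b$ decays, $E$ is skew, so $Ex$ is a Killing field. Subtracting it and using (1.3.3) completes the proof. ∎

### 3.2. The expansion

Let $\Gamma$ be a closed trajectory as in Theorem 2.1, so that $q=m-1$. Substitute $y=rx$, $\theta=r\tau$ and $dt=r\,d\sigma$, and write
$$g=r^2u_0(t)^2\,\bar\gamma_r(t).$$
The coefficients of $\bar\gamma_r(t)$ at $x$ are those of $u_0^{-2}g$ at $(t,rx)$. Thus $\bar\gamma_r=e+rA+O(r^2)$, with $A$ linear in $x$.

Fix a function $\chi(|x|)$ equal to $0$ for $|x|\le2$ and to $1$ for $|x|\ge3$. We look for the new metric on $\Gamma\times\Sigma_q$ in the form $r^2u_0^2\gamma_r$, where
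$$\gamma_r(t)=G+\chi(\bar\gamma_r-e)+ra_1(t)+r^2a_2(t),\qquad a_j=O(|x|^{j-1/2}). \tag{3.2.1}$$
The $a_j(t)$ are invariant tensors. Here and below, all bounds are understood to hold for the $t$-derivatives as well.

For a family $\gamma(t)$ of invariant metrics, let $R_r(\gamma)(t)$ be the Ricci tensor, along $\sigma=0$, of the metric $u_0(t+r\sigma)^2\gamma(t+r\sigma)$. Then $R_r(\gamma_r)$ is the Ricci tensor of $r^2u_0^2\gamma_r$. It is smooth in $r$ across $r=0$, and on compact sets
$$R_r(\gamma_r)=r(La_1+S_1)+r^2(La_2+S_2)+O(r^3). \tag{3.2.2}$$
Here $S_1$ involves neither $a_1$ nor $a_2$, and $S_2$ does not involve $a_2$.

Let $J(\sigma,x,\tau)=(-\sigma,-x,\tau)$. We call a tensor $a$ *even* if $J^*a=a$ and *odd* if $J^*a=-a$. Put $D_r=R_r(\gamma_r)-R_r(\bar\gamma_r)$.

**Lemma 3.2.3.** (i) *There is $c>0$ such that, for $|x|\ge3$, $r|x|\le c$ and $0\le j\le3$,*
$$\partial_r^jD_r=O(|x|^{j-5/2})$$
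*uniformly in $r$. In particular, $S_j=O(|x|^{j-5/2})$ for $j=1,2$.*

(ii) *$S_1$ is odd and $\beta S_1=0$. If $a_1$ is odd and $La_1+S_1=0$, then $S_2$ is even and $\beta S_2=0$.*

*Proof.* (i) On an annulus where $|x|$ is comparable to $R$, divide $\sigma,x,\tau$ by $R$, and put $\xi=rR$. The coefficients of $\bar\gamma_r$ become those of $u_0^{-2}g$ at $(t,\xi x)$. Those of $\gamma_r-\bar\gamma_r$ become
$$R^{-1/2}(\pi_0+\xi\pi_1+\xi^2\pi_2),$$
with the $\pi_j$ bounded in every $C^l$, independently of $R$.

For $\xi\le c$, the difference of the two Ricci tensors is a smooth function of $\xi$, of the factor $R^{-1/2}$, and of the jets of the $\pi_j$. It vanishes when that factor is replaced by zero. So all its $\xi$-derivatives are $O(R^{-1/2})$. Returning to the original coordinates multiplies the components by $R^{-2}$, and $\partial_r=R\,\partial_\xi$. This proves the estimate.

The components of $R_r(\bar\gamma_r)$ are $r^2$ times those of $\mathrm{Ric}_g$ at $(t,rx)$. They are $O(r^3)$, since $\mathrm{Ric}_g=0$ along $\Gamma$. So for $|x|\ge3$, the tensors $D_r$ and $R_r(\gamma_r)$ have the same Taylor coefficients in $r$ up to order two. This gives the bound on $S_j$.

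(ii) We have $J^*\bar\gamma_r=\bar\gamma_{-r}$ and $J^*R_r(\gamma)=R_{-r}(J^*\gamma)$, which give the parities. Suppose that the terms of (3.2.2) of order below $j$ vanish, and take $a_j=0$. A $\sigma$-derivative costs a factor $r$, so the coefficient of $r^j$ in the contracted Bianchi identity is $\beta S_j=0$. ∎

### 3.3. The balancing condition

**Lemma 3.3.1.** *For all $t$ and $i$, $\int_{\Sigma_q}\langle S_1(t),\nabla^2f_i\rangle=0$.*

*Proof.* The tensor $\bar S=S_1-\frac12(\operatorname{tr}S_1)G$ is divergence free, and $\nabla^2f_i$ is trace free. Hence
$$\int_{\Sigma_q}\langle S_1,\nabla^2f_i\rangle=\lim_{R\to\infty}\int_{|x|=R}\bar S(\nabla f_i,\mathbf n), \tag{3.3.2}$$
where $\mathbf n$ is the outer normal. Note that $\bar S$ is the coefficient of $r$ in the Einstein tensor of our metric when $a_1=0$.

We compute the flux by linearizing about the background. Fix $t$ and normalize $u_0(t)=1$. The metric
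$$g^{(r)}=u_0(t+r\sigma)^2\bar\gamma_r(t+r\sigma)$$
is smooth across $x=0$, and its Einstein tensor is $O(r^2)$. Apply the linearized Einstein operator of $g^{(r)}$ to the locally integrable tensor $u_0(t+r\sigma)^2Q$, in the sense of distributions. Write the result as $\mathcal E_0+r\mathcal E_1+O(r^2)$.

By (1.2.1),
$$Q-\tfrac12(\operatorname{tr}Q)\,e=-\tfrac4{q-2}|x|^{2-q}\,T,\qquad T=d\sigma^2+(q-1)d\tau^2 .$$
This tensor is divergence free. Therefore $\mathcal E_0=c_qT\delta_0$, where $\delta_0$ is the Dirac mass at $x=0$ and $c_q$ is a constant.

The distribution $\mathcal E_1$ is independent of $\sigma$, because the Einstein tensor is unchanged by constant rescaling. It is homogeneous of degree $1-q$ in $x$, so it is a locally integrable function. By (1.2.1), $\bar S=\mathcal E_1+O(|x|^{3-2q})$ at infinity. Thus (3.3.2) is $\ell_q$ times the Euclidean flux of $\mathcal E_1(\partial_i,\cdot)$ through a sphere about the origin.

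The linearized Bianchi identity gives $\operatorname{div}_{g^{(r)}}(\mathcal E_0+r\mathcal E_1)=O(r^2)$. Recall that, for a symmetric tensor $F$,
$$(\operatorname{div}F)_i=|g|^{-1/2}\partial_\mu\big(|g|^{1/2}g^{\mu\nu}F_{\nu i}\big)-\tfrac12F^{\mu\nu}\partial_ig_{\mu\nu}.$$
Since $T_{\nu i}=0$, the terms of order $r$ give
$$\sum_j\partial_j(\mathcal E_1)_{ij}=\frac{c_q}2\big(\partial_iA_{\sigma\sigma}+(q-1)\partial_iA_{\tau\tau}\big)\delta_0 .$$
As $q-1=m-2$, the expression in parentheses equals
$$\frac{\partial}{\partial y_i}\log\big(u^{2(q-1)}h_{tt}\big)\Big|_{y=0}=\frac{\partial}{\partial y_i}\log\hat h_{tt}\Big|_{y=0}.$$
By (1.4.1), $\hat h(\partial_t,\partial_{y_i})=0$ along $\Gamma$. So this quantity vanishes for all $i$ exactly when $\Gamma$ is a geodesic of $\hat h$. ∎

### 3.4. Completion of the proof

*Proof of Theorem 2.1.* Suppose first that $\Gamma$ is a curve.

*The corrections.* By Lemmas 3.1.1 and 3.3.1 and (1.3.1), we can solve $\Delta a_1=-2S_1$ with $a_1=O(|x|^{1/2})$. We take $a_1$ odd. The form $\beta a_1$ is harmonic and decays, so it vanishes. Thus $La_1+S_1=0$.

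Now $S_2$ is even, while every decaying element of the kernel of $\Delta$ is odd by Lemma 3.1.1. So we can solve $\Delta a_2=-2S_2$ with $a_2=O(|x|^{3/2})$ even. The form $\beta a_2$ is harmonic, even, and $O(|x|^{1/2})$. Since $d\sigma$ and the $df_i$ are odd, (1.3.3) gives $\beta a_2=0$. Thus $La_2+S_2=0$.

By (3.2.2), Lemma 3.2.3(i) and Taylor's formula,
$$|R_r(\gamma_r)|\le Cr^3\quad(|x|\le3),\qquad |D_r|\le Cr^3|x|^{1/2}\quad(3\le|x|\le c/r). \tag{3.4.1}$$

*The metric.* Shrink $V$ so that it lies in $\{|y|<c\}$ and misses an open part of the flat set. Fix a cut-off $\psi(y)$ supported in $V$ and equal to $1$ near $\Gamma$. Define
$$g_r=\psi\,r^2u_0^2\gamma_r+(1-\psi)g .$$
Properties (2.1.1) and (2.1.2) follow from (3.2.1). Moreover, as $r\to0$,
$$g_r=(1+o(1))\,r^2u_0^2G\quad(|y|\le r^{1/2}),\qquad g_r=(1+o(1))\,g\quad(|y|\ge r^{1/2}). \tag{3.4.2}$$
In particular $g_r$ is positive definite. By invariance it has the form $h_r+u_r^2d\theta^2$. It closes up smoothly at $|y|=r$ with period $r\ell_q$, which is smaller than all earlier periods.

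Passing to norms with respect to $g_r$ multiplies the bounds (3.4.1) by at most $Cr^{-2}$, so these errors are $O(r^{1/2})$. On $\operatorname{supp}d\psi$, we have $g_r-g=O(r^{1/2})$ in $C^2$. Also $|\mathrm{Ric}_g|=O(r^{1/2})$ for $|y|\le r^{1/2}$. Together with (3.4.2), this gives
$$\sup|\mathrm{Ric}_{g_r}|\le\sup|\mathrm{Ric}_g|+o(1)<\Lambda .$$
Hence $P_r$ is a perforation.

If $\Gamma$ is a point, put $g_r=\psi\,r^2g_m+(1-\psi)g$, with $y=rx$ and $\theta=r\tau$. This is Anderson's cut-off [An2]. Its Ricci tensor is $O(r^{m-2})$ near $\Gamma$. Properties (2.1.1), (2.1.2) and the analogue of (3.4.2) are immediate.

*Distances.* The base metric of $g_q$ lies between $|dx|^2$ and a constant multiple of $|dx|^2$. So in both cases (3.4.2) gives
$$(1-o(1))h\le h_r\le Ch,$$
and $h_r\to h$ away from $\Gamma$. In particular $d_{h_r}\ge d_h-o(1)$.

For the reverse inequality, fix a small $a>0$ and a finite $a$-net in $B\setminus\Gamma$. Since $q\ge3$, points of the net are joined by almost minimizing curves that miss $\Gamma$. For $r$ small, any two points of $B_r$ at $h$-distance at most $a$ are joined in $B_r$ by a curve of length at most $Ca$. Hence $d_{h_r}\le d_h+C'a+o(1)$, with $C'$ independent of $a$. The remaining conditions in (2.1.3) are clear. ∎

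## 4. Proof of Theorem 2.2

A *direction* is a tangent ray at an interior point of $B$. Angles are the same for $h$ and $\hat h$. We call a direction *lit* if its backward trajectory reaches the flat set. Lit directions form an open set.

### 4.1. Recurrence

**Lemma 4.1.1.** *Almost every direction has a trajectory that is defined for all time and is recurrent.*

*Proof.* Put $p=m-2$. Near $\partial B$, the function $u$ is comparable to the $h$-distance from $\partial B$. So $\{u<a\}$ has $\hat h$-volume $O(a^{pm+1})$, and a unit speed trajectory needs time at least $ca^{p+1}$ to pass from $u=a$ to $u=a/2$.

By invariance of the Liouville measure, the directions over $\{u>a\}$ whose trajectories reach $\{u=a/2\}$ within a fixed time therefore have measure $O(a^{p(m-1)})$. Letting $a\to0$ shows that almost all trajectories are complete. The total measure is finite, so Poincaré's recurrence theorem applies. ∎

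### 4.2. Scattering

**Lemma 4.2.1.** *Let $\Gamma$ and $P_r$ be as in Theorem 2.1. Let $c$ be a compact broken trajectory of $P$ that meets $\Gamma$ only at its single corner. Suppose that $c$ arrives there in direction $v$ and leaves in direction $w$, and assume:*

- *if $\Gamma$ is a point, that $v$ and $w$ are linearly independent;*
- *if $\Gamma$ is a curve, that $v$ and $w$ make the same angle $\alpha$ with $\dot\Gamma$, and that their normal components are linearly independent.*

*Then there are trajectories $c_r$ of $P_r$ converging to $c$ uniformly, and smoothly away from the corner. The part of $c_r$ near the corner is embedded.*

*Proof.* If $\Gamma$ is a point, put $\alpha=\pi/2$. By (2.1.2), the dilated metrics $\hat h_r$ converge to a constant multiple of
$$U^{2p}\big(d\sigma^2+W^2(ds^2+g_S)\big),\qquad p=m-2,$$
where $d\sigma^2$ is omitted if $\Gamma$ is a point.

Consider a unit speed geodesic of this model with $\sigma$-momentum $\cos\alpha$ and angular momentum $j>0$. It projects to a great circle of $S^{q-1}$, and its angle $\phi$ along that circle satisfies
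$$\Big|\frac{d\phi}{ds}\Big|=\frac j{\sqrt{F(s)-j^2}},\qquad F=(U^{2p}-\cos^2\alpha)W^2 .$$
On the interval where $F>0$, the function
$$(\log F)'=\frac{(U^{2p})'}{U^{2p}-\cos^2\alpha}+2U$$
is positive. It tends to $\infty$ at the left endpoint and to $2$ as $s\to\infty$. So the geodesic comes in from infinity, turns once, and returns to infinity. Both ends make the angle $\alpha$ with $\partial_\sigma$.

Substituting $F=j^2e^\xi$, the total angle swept is
$$\Theta(j)=2\int_0^\infty\frac{d\xi}{(\log F)'\,\sqrt{e^\xi-1}} .$$
By dominated convergence, $\Theta$ is continuous, $\Theta\to0$ as $j\to0$, and $\Theta\to\pi$ as $j\to\infty$. When $\Theta\in(0,\pi)$, the geodesic is embedded, and the normal components of its two asymptotic directions make the angle $\pi-\Theta$. By rotational symmetry, some embedded geodesic of the model has asymptotic directions $v$ and $w$.

Let $c_r$ have the dilated initial data of this geodesic at its turning point. For fixed large $R$ and $r\to0$, it follows the model until $|y|=Rr$. Beyond that, (2.1.1) bounds the Euclidean curvature of $c_r$ in our coordinates by
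$$C(1+r^{1/2}|y|^{-3/2}).$$
As long as its direction stays near $w$, the quantity $|y|$ increases at a definite rate. Hence the direction changes by at most $C(a+R^{-1/2})$ before $|y|$ reaches a small number $a$, and so it does stay near $w$.

Away from $\Gamma$ the metrics converge smoothly. Letting $r\to0$, and then $R\to\infty$ and $a\to0$, we see that the outgoing half of $c_r$ converges to the trajectory of $w$. The incoming half is treated in the same way. ∎

### 4.3. Closing a lit trajectory

**Lemma 4.3.1.** *Let $w$ be a lit direction at a point $y_0$, with complete recurrent trajectory. Let $\mathcal C$ be a finite set of compact trajectory arcs. Assume that no arc of $\mathcal C$ covers a subarc twice, that no two lie on the same trajectory, and that none lies on the trajectory of $w$.*

*Then for every $\epsilon>0$ there is an $\epsilon$-refinement $P'$, equal to $P$ near $y_0$ and near the endpoints of these arcs, such that:*

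(i) *$P'$ has an embedded closed trajectory $\Gamma$ tangent to $w$;*

(ii) *each arc of $\mathcal C$ agrees near its endpoints with a trajectory arc of $P'$ that misses $\Gamma$, except at endpoints equal to $y_0$.*

*Proof.* We first construct a closed broken trajectory $\gamma$ through $w$. If the trajectory of $w$ is closed, let $\gamma$ traverse it once. Otherwise, since $w$ is lit and recurrent, an arc of its trajectory through $w$ has both ends in one convex ball of the flat set. Join these ends by two segments through a generic point of the ball.

In either case, the curves in $\mathcal C\cup\{\gamma\}$ have finitely many crossings and self-crossings. We may assume that the corners of $\gamma$ are distinct from these and from $y_0$, and have angles in $(0,\pi)$.

We make two kinds of local change.

At each corner, drill a round hole by Theorem 2.1, in a neighborhood $V$ that meets no other strand. Replace the part of $\gamma$ near the corner by the trajectory from Lemma 4.2.1.

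At each passage of one of our curves through a crossing, replace a short subarc by a nearby trajectory arc. We leave unchanged the passage of $\gamma$ at $w$ and the ends of the arcs in $\mathcal C$. Nearby trajectories foliate a neighborhood of the subarc, and the leaves meeting a given curve form a null set because $m\ge3$. So the replacements can be chosen to remove all crossings involving $\gamma$, except those allowed in (ii).

Now connect the new pieces to the old curves by interpolation. Do this in fixed small disjoint balls, each meeting only one strand and missing $y_0$, the endpoints, and the sets $V$. The resulting closed curve $\Gamma$ is embedded. The $\hat h$-curvature vectors $\kappa$ of the resulting curves are supported in these balls, and are as small as we like in $C^\infty$.

Choose a $C^\infty$-small function $f$ supported in these balls, such that $f=0$ and $(m-2)\nabla^{\hat h}f=\kappa$ along the curves. Replacing $u$ by $e^fu$ turns all the curves into trajectories. This does not change $h$, and it preserves the strict inequality (1.1.2). ∎

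### 4.4. Completion of the proof

A *route* to $O$ is a broken trajectory that has a lit initial direction and ends in $O$. Consider a corner with incoming direction $w_-$ and outgoing direction $w_+$. We call it *served* if there is a lit direction $v$ at the same point with
$$\angle(v,w_-)=\angle(w_+,w_-)\in(0,\pi).$$
The reason for this definition is that a tube along $w_-$ can scatter $v$ into $w_+$. Being served is an open condition on the corner, because lit directions form an open set.

*Proof of Theorem 2.2.* The interior of $B$ is connected and contains the flat set, so a route to $O$ exists. We prove the theorem for all $P$ and $\epsilon$ simultaneously, by induction on the pair
$$(\text{number of unserved corners},\ \text{number of corners})$$
of a route, ordered lexicographically.

*Case 0: there is no corner.* Then there is a lit direction at a point of $O$. By Lemma 4.1.1 we may assume that its trajectory is complete and recurrent. Apply Lemma 4.3.1 with $\mathcal C=\emptyset$, then Lemma 1.4.2(ii), then Theorem 2.1. For $r$ small, the new tube has a meridian in $O$.

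*Case 1: the first corner is not served.* Let $w_\pm$ be its directions, and put $\alpha=\angle(w_-,w_+)\in(0,\pi]$. The direction $w_-$ is lit. Along a shortest great circle arc from $w_-$ to $w_+$, choose directions
$$w_0=w_-,\ w_1,\ \dots,\ w_l=w_+,\qquad \angle(w_-,w_j)=2^{j-l}\alpha\quad(j\ge1),$$
with $l\ge2$ so large that $w_1$ is lit.

The turn from $w_0$ to $w_1$ is served by $w_1$. For $j\ge1$, the turn from $w_j$ to $w_{j+1}$ is served by $w_-$. Replace the corner by $l$ corners close to these turns, separated by very short segments, and continue close to the rest of the route. By openness, the new corners are served, the old served corners remain served, and the endpoint remains in $O$. The new route has fewer unserved corners.

*Case 2: the first corner is served.* Let $y_0$ be the corner and $v$ a direction serving it. Let $\mathcal C$ consist of the segments of the route after $y_0$, together with one arc for each served corner. That arc starts in the flat set and arrives at the corner in a serving direction. After a small perturbation we may assume:

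- the trajectory of $w_-$ is complete and recurrent;
- the components of $v$ and $w_+$ orthogonal to $w_-$ are linearly independent;
- the only ends of arcs of $\mathcal C$ at $y_0$ are those with directions $v$ and $w_+$;
- $w_-$ and $\mathcal C$ satisfy the hypotheses of Lemma 4.3.1.

For the last point, note that one trajectory has only countably many directions at a given point, while a serving direction can be moved in an open subset of an $(m-2)$-sphere. If an arc runs around a closed trajectory, we omit its full periods.

Apply Lemma 4.3.1 to obtain a closed trajectory $\Gamma$ tangent to $w_-$, and then apply Lemma 1.4.2(ii). The second change is $C^1$-small and preserves the angles at $y_0$, so it only slightly moves the two arcs ending there. All other arcs of $\mathcal C$, and the starting points of all serving arcs, are disjoint from $\Gamma$. Drill along $\Gamma$ by Theorem 2.1, in a neighborhood $V$ that misses them. The total change can be made an $\epsilon/2$-refinement.

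Apply Lemma 4.2.1 to the arc arriving in direction $v$, followed by the segment leaving in direction $w_+$. It gives an unbroken trajectory of the new perforation that starts in the flat set. This trajectory ends arbitrarily close to the end of that segment, in both position and direction. Continue it close to the rest of the route. By openness, served corners remain served and the endpoint remains in $O$.

The new route has one corner fewer and no additional unserved corners. The induction hypothesis, applied to the new perforation with $\epsilon/2$, completes the proof. ∎

This also completes the proof of Theorem A.

## 5. Proof of Theorem B

Let $M_i$ be the sequence from Section 2, and fix $\rho>0$. Since $X$ is compact, there is a finite set of boundary components such that every $\rho/4$-ball of $X$ meets two of them.

For each pair $H\ne H'$ in this set, choose positive integers $a,b$ with $a\ell_H=b\ell_{H'}$. By (1.1.1) these exist and $a\ne b$. In the lattice defining $M_i$,
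$$av_H-bv_{H'}=(0,(a-b)\eta_i).$$
Let $k$ be the product of the numbers $|a-b|$. It does not depend on $i$.

For $i$ large and $x\in M_i$, let $\Omega$ be the preimage of the $3\rho/4$-ball about the image of $x$ in $B_i$. Then $\Omega$ is connected and $T^2$-invariant, and $\Omega\subset B_\rho(x)$. For some pair $H,H'$, the circles $v_H$ and $v_{H'}$ are both contractible in $\Omega$. Hence so is the loop $(0,k\eta_i)$.

By (1.1.5), $\partial_z$ is a Killing field of unit length, so its orbits are geodesics. Therefore, in the universal cover of $B_\rho(x)$, every point of $B_{\rho/2}(\tilde x)$ lies on a closed geodesic of length at most $k\eta_i$, and $k\eta_i\to0$.

Suppose that $\mathrm{vol}(B_\rho(\tilde x_i))\ge v>0$ along a subsequence. By [CC], a limit of the balls $B_{\rho/4}(\tilde x_i)$ contains a point with tangent cone $\mathbb R^{m+2}$. By volume convergence and Anderson's $\epsilon$-regularity theorem [An1], points converging to it have $C^{1,\alpha}$-harmonic radius bounded below. But a chart of fixed size with uniformly bounded Christoffel symbols cannot contain arbitrarily short closed geodesics. This contradiction proves Theorem B. ∎

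## References

[AM] V. Agostiniani, L. Mazzieri, *On the geometry of the level sets of bounded static potentials*, Comm. Math. Phys. 355 (2017).

[An1] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[An2] M. Anderson, *Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem*, Duke Math. J. 68 (1992).

[An3] M. Anderson, *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. 73 (2006).

[Ba] R. Bartnik, *The mass of an asymptotically flat manifold*, Comm. Pure Appl. Math. 39 (1986).

[CC] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).

[CE] J. Camps, R. Emparan, *Derivation of the blackfold effective theory*, J. High Energy Phys. (2012).

[CFG] J. Cheeger, K. Fukaya, M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992).

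[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

[CT] J. Cheeger, G. Tian, *Curvature and injectivity radius estimates for Einstein 4-manifolds*, J. Amer. Math. Soc. 19 (2006).

[EHNO] R. Emparan, T. Harmark, V. Niarchos, N. Obers, *Essentials of blackfold dynamics*, J. High Energy Phys. (2010).

[Fu] K. Fukaya, *A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters*, J. Differential Geom. 28 (1988).

[HNW] E. Hupp, A. Naber, K.-H. Wang, *Lower Ricci curvature and nonexistence of manifold structure*, Geom. Topol. 29 (2025).

[Hu] H. Huang, *Fibrations, and stability for compact group actions on manifolds with local bounded Ricci covering geometry*, arXiv:2002.07383.

[Ko] H. Kodama, *Perturbative uniqueness of black holes near the static limit in all dimensions*, Progr. Theoret. Phys. 112 (2004).

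[LM] R. Lockhart, R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985).

[Na] A. Naber, *Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds*, SIGMA 16 (2020).

[NZ] A. Naber, R. Zhang, *Topology and ε-regularity theorems on collapsed manifolds with Ricci curvature bounds*, Geom. Topol. 20 (2016).

[Ro] X. Rong, *Collapsed manifolds with local Ricci bounded covering geometry*, arXiv:2211.09998.

[Wa] J. Wang, *Fibrations and nilpotent collapsing structure*, arXiv:2611.23726.

[Zh] S. Zhou, *Examples of Ricci limit spaces with infinite holes*, preprint (2024).
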